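\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\title{Do stationary measures satisfy the multifractal formalism?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\veps}{\varepsilon}
\def\dimh{\dim_{\mathcal H}}
\def\dimp{\dim_{\mathcal P}}
\def\A{\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{THMA}{Theorem A (Peres--Solomyak, Feng)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{abstract}
We study the stationary measures of random conformal maps which contract on average, with no separation, discreteness or Diophantine assumption. Their $L^q$-spectrum $\tau$ exists as a limit, and is the Legendre transform of their Hausdorff spectrum, for every $q>0$. For group actions this is also true for every $q<0$. The multifractal formalism holds at every derivative $\tau'(q)$ in these ranges, and at all the exponents attached to $q\in(0,1)$, phase transitions included. This applies to all self-conformal measures, to Furstenberg measures of M\"obius groups and to random $C^1$ diffeomorphisms of the circle.
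\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a Borel probability measure whose support is a compact set $K\subset\mathbb R^d$. Our balls are closed, centered in $K$ and regarded as subsets of $K$. Logarithms are to base 2. We call a set $Z\subset K$ \emph{$n$-separated} if its points are at mutual distances greater than $2^{-n}$. For $x\in K$ and $q\in\mathbb R$, put
$$m_n(x)=\mu\big(B(x,2^{-n})\big),\qquad S_n(q)=\sup\Big\{\sum_{x\in Z}m_n(x)^q;\ Z\textrm{ is $n$-separated}\Big\}.$$
The \emph{$L^q$-spectrum} of $\mu$ and its Legendre transform are
$$\tau(q)=\liminf_{n\to+\infty}\frac{-\log S_n(q)}n,\qquad \tau^*(\alpha)=\inf_{q\in\mathbb R}\big(q\alpha-\tau(q)\big).$$
The function $\tau$ is concave, and it is finite on $[0,+\infty)$. We write $\tau'(q^\pm)$ for its one-sided derivatives, with $\tau'(0^+)=\lim_{q\downarrow0}\tau'(q^+)$. For $\alpha\in[0,+\infty]$, let
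$$E(\alpha)=\Big\{x\in K;\ \lim_{r\to0}\frac{\log\mu\big(B(x,r)\big)}{\log r}=\alpha\Big\}.$$
We denote by $\dimh$ and $\dimp$ the Hausdorff and the packing dimension.

The multifractal formalism comes from physics (\cite{HP83}, \cite{FP85}, \cite{HJKPS86}). It makes two predictions for the measures produced by a dynamics. The first one is that the liminf defining $\tau(q)$ is a limit. The second one is that
$$\dimh\big(E(\alpha)\big)=\dimp\big(E(\alpha)\big)=\tau^*(\alpha),$$
in which case we say that \emph{the formalism holds at $\alpha$}. Some structure is certainly required. Indeed, Bayart \cite{Bay12} has computed the lower and the upper $L^q$-dimensions of a Baire typical measure on $K$, and they are in general different: for $q\in(0,1)$, one is zero and the other is the upper box dimension of $K$. The problem is thus to know which structure is enough.

Both predictions are true for self-similar and self-conformal measures under the open set condition (\cite{CM92}, \cite{Ols95}, \cite{Pat97}). When arbitrary overlaps are allowed, the general result is the following one, from \cite{PS00} and \cite{Fen07}.

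\begin{THMA}
Let $\mu$ be a self-conformal measure, generated by finitely many $C^{1+\gamma}$ conformal contractions. Then $\tau(q)$ is a limit for every $q>0$. If $q\geq1$ and $\tau'(q)$ exists, then the formalism holds at $\tau'(q)$.
\end{THMA}

\begin{remark}
For $q\in(0,1)$, the formalism has been obtained under additional hypotheses. Feng and Lau \cite{FL09} assume the weak separation condition, and Feng \cite{Fen12} its asymptotic version. Barral and Feng \cite{BF21} treat the systems of similarities all of whose self-similar measures have the expected dimension. After the solution of the exact overlaps conjecture (\cite{Ope26}, \cite{KK26}), this includes the systems of the line without exact overlaps. For $q<0$, overlaps can destroy the formalism \cite{HL01}.
\end{remark}

\begin{remark}
Less is known when the maps are not contractions. Tanaka \cite{Tan17} has computed the Hausdorff spectrum of the harmonic measure of a finitely supported walk on a word hyperbolic group, on the boundary of that group. For general subgroups of $SL_2(\mathbb R)$ and for groups of circle diffeomorphisms, stationary measures are known to be exact dimensional (\cite{HS17}, \cite{HJX26}). See also \cite{Rus26} for the Frostman exponent of Furstenberg measures, and \cite{Usu25} for their $L^q$-dimensions, $q>1$, in the uniformly hyperbolic Diophantine case.
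\end{remark}

Two questions arise from Theorem A.
\begin{itemize}
\item Does the formalism hold for every self-conformal measure in the range $q\in(0,1)$?
\item Is it a consequence of stationarity alone? For instance, does it hold for the Furstenberg measure of a dense subgroup of $SL_2(\mathbb R)$, where no map is a contraction and all the pieces overlap completely? Can negative values of $q$ be reached?
\end{itemize}
We give positive answers, in the following framework.

\begin{definition}\label{DEFSYS}
Let $\A$ be a compact metric space and let $P$ be a probability measure with support $\A$. Let $g_i:K\to K$ and $|g_i'|:K\to(0,+\infty)$, $i\in\A$, be such that $g_i(x)$ and $|g_i'|(x)$ are continuous in $(i,x)$. For a word $u=i_1\dots i_k$, set $|u|=k$, $g_u=g_{i_1}\circ\dots\circ g_{i_k}$, and define $|g_u'|$ by the chain rule. We still write $P$ for the product measure on each $\A^k$. These data form a \emph{conformal system} if the following conditions hold.
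\begin{enumerate}[(C1)]
\item \emph{Conformality.} For every $\veps>0$ there is $\delta>0$ such that, for $i\in\A$, $y\in K$ and $z,z'\in B(y,\delta)$,
$$2^{-\veps}|g_i'|(y)\,\|z-z'\|\leq\|g_i(z)-g_i(z')\|\leq2^{\veps}|g_i'|(y)\,\|z-z'\|.$$
\item \emph{Contraction on average.} For some $k\geq 1$, $\max_{y\in K}\int_{\A^k}\log|g_u'|(y)\,dP(u)<0$.
\item \emph{Minimality.} No nonempty proper closed subset of $K$ is mapped into itself by all the $g_i$.
\end{enumerate}
The system is \emph{invertible} if each $g_i$ is a bijection of $K$. A probability measure $\mu$ on $K$ is \emph{stationary} if $\mu=\int g_i\mu\,dP(i)$, where $g\mu=\mu\circ g^{-1}$.
\end{definition}

By (C3), the support of a stationary measure is $K$. Here is the main result.

\begin{theorem}\label{THMMAIN}
Let $\mu$ be a stationary measure of a conformal system. Then $\tau(q)$ is a limit in each of the three cases below, and the formalism holds at the indicated exponents.
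$$\begin{array}{c|c|c|}
&\textrm{System}&\textrm{The formalism holds at}\\ \hline
&&\\
q>1&\textrm{arbitrary}&\alpha=\tau'(q),\textrm{ whenever it exists}\\
&&\\ \hline
&&\\
q\in(0,1)&\textrm{arbitrary}&\textrm{every finite }\alpha\in[\tau'(1^-),\tau'(0^+)]\\
&&\\ \hline
&&\\
q<0&\textrm{invertible}&\alpha=\tau'(q),\textrm{ whenever it exists}\\
&&
\end{array}$$
\end{theorem}

No differentiability is needed in the second line. In the first line it cannot be omitted: any $q>1$ can be a corner of $\tau$ such that the formalism fails on the whole of $(\tau'(q^+),\tau'(q^-))$, see Example \ref{EXCORNER}. In the third line, the limit may be $-\infty$.

If the Legendre transform is taken in the other direction, as in the formula of Frisch and Parisi, then corners play no role. For an invertible system, we call $x\in K$ \emph{expandable} if $|g_u'|(g_u^{-1}x)<1$ for some word $u$.

\begin{theorem}\label{THMFP}
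Let $\mu$ be a stationary measure of a conformal system. Then
\begin{equation}\label{EQFP}
\lim_{n\to+\infty}\frac{-\log S_n(q)}n=\inf\big\{q\alpha-\dimh\big(E(\alpha)\big);\ \alpha\in[0,+\infty],\ E(\alpha)\neq\varnothing\big\}
\end{equation}
for every $q>0$. Suppose moreover that the system is invertible.
\begin{enumerate}[(a)]
\item If all the points of $K$ are expandable, then $\tau$ is finite and \eqref{EQFP} holds for every $q\in\mathbb R$.
\item Otherwise, both sides of \eqref{EQFP} are equal to $-\infty$ for every $q<0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{COREX}
Theorems \ref{THMMAIN} and \ref{THMFP} apply to the following measures.
\begin{enumerate}[(a)]
\item Every self-similar measure, and every $C^1$ self-conformal measure, on $\mathbb R^d$.
\item The Furstenberg measure of every compactly supported law $P$ on the M\"obius group of a sphere, for instance on $PSL_2(\mathbb R)$ or $PSL_2(\mathbb C)$, provided no probability measure on the sphere is invariant under $\supp(P)$.
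\item Every ergodic stationary measure of a compactly supported law $P$ on $\mathrm{Diff}^1(\mathbb S^1)$, provided no probability measure on $\mathbb S^1$ is invariant under $\supp(P)$.
\end{enumerate}
In (b) and (c), the system is invertible if $\mu$ has full support, or if the semigroup generated by $\supp(P)$ is a group, in particular if $P$ is symmetric.
\end{corollary}

Let us describe the proofs. A stopping time argument shows that, at scale $2^{-n}$, $\mu$ is essentially an average of almost similar copies of itself. The error is smaller than any prescribed exponential, so that it does not affect large deviations. Our stopping times are hyperbolic times in the sense of Alves \cite{Alv00}; such times are also used in \cite{HJX26}. Convexity then compares different scales, as in \cite{PS00}. For $q>1$, we adapt the one-sided Gibbs measures of Feng \cite{Fen07}, and we conclude as Brown, Michon and Peyri\`ere do in \cite{BMP92}.

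The two other ranges each rest on a further observation. For $q<0$, invertibility implies that every copy which contributes to a small ball has this whole ball in its support. One can therefore use the convexity of $t\mapsto t^q$. For $q\in(0,1)$, we concatenate families of heavy balls, as in the Moran constructions of \cite{Fen12}. There, separation is what allows one to replace a ball by a single map. We keep instead all the maps which charge the ball, and we choose one of them at random. Overlaps may then spread the mass at later scales. But spreading increases the sums $S_n(q)$ when $q<1$, so that it cannot occur for families which already realize $\tau(q)$.

\smallskip

Section \ref{SECPREL} contains the decomposition of $\mu$. Sections \ref{SECSMALL} and \ref{SECCONVEX} give the proof of Theorem \ref{THMMAIN}, and Section \ref{SECFP} those of Theorem \ref{THMFP} and Corollary \ref{COREX}. In Section \ref{SECCONC}, we come back to the $L^q$-dimensions of \cite{Bay12} and we discuss optimality.

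\section{Preliminaries}\label{SECPREL}

The letter $C$ stands for a constant which may change from one occurrence to the next. It may depend on the system and on the parameters already fixed, but never on scales or points. A map $g$ \emph{has ratios in $[\lambda,\lambda']$ on $F$} if $\lambda\|z-z'\|\leq\|g(z)-g(z')\|\leq\lambda'\|z-z'\|$ for all $z,z'\in F$.

\subsection{Facts about arbitrary measures}
We shall use three elementary facts without further comment. An $n$-separated set has at most $C2^{dn}$ points. If $Z$ is a maximal $n$-separated subset of $F$, then the balls $B(x,2^{-n})$, $x\in Z$, cover $F$. For fixed $l$, an $(n+l)$-separated set is the union of at most $C$ sets which are $n$-separated; hence the sum of $m_n(x)^q$ over such a set is at most $CS_n(q)$.

\begin{lemma}\label{LEMOVERLAP}
Let $q>1$, $\Lambda\geq1$ and $M\geq 1$. Let $(F_l)$ be Borel sets of diameter at most $\Lambda2^{-n}$, such that each point belongs to at most $M$ of them. Then
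$$\Big(\sum_l\mu(F_l)^q\Big)^{1/q}\leq CM\Lambda^dS_n(q)^{1/q}.$$
\end{lemma}
\begin{proof}
Take a maximal $n$-separated set $Z$ and a Borel partition of $K$ into sets $Q_x\subset B(x,2^{-n})$, $x\in Z$. Each $F_l$ meets at most $C\Lambda^d$ of them, so that $\mu(F_l)^q\leq(C\Lambda^d)^{q-1}\sum_x\mu(F_l\cap Q_x)^q$. Moreover $\sum_l\mu(F_l\cap Q_x)^q\leq\big(Mm_n(x)\big)^q$.
\end{proof}

The upper bound in the formalism is classical (see \cite{Ols95}).

\begin{lemma}\label{LEMUPPER}
If $\alpha$ is finite and $E(\alpha)\neq\varnothing$, then $\dimh\big(E(\alpha)\big)\leq\dimp\big(E(\alpha)\big)\leq\tau^*(\alpha)$.
\end{lemma}
\begin{proof}
Let $q\in\mathbb R$ and $\gamma>0$. Let $F_p$ be the set of points $x$ such that $|\log m_n(x)+n\alpha|\leq\gamma n$ for all $n\geq p$. For $n\geq p$, an $n$-separated subset of $F_p$ has at most $2^{n(q\alpha+|q|\gamma)}S_n(q)$ points. So, if $F_p$ is nonempty, its upper box dimension is at most $q\alpha-\tau(q)+|q|\gamma$. Finally, $E(\alpha)\subset\bigcup_pF_p$.
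\end{proof}

\subsection{Almost similar copies of a stationary measure}
From now on, $\mu$ is a stationary measure of a conformal system. There exist $s,\kappa>0$ such that
\begin{equation}\label{EQMOMENT}
\int_{\A^k}|g_u'|(y)^s\,dP(u)\leq C2^{-2\kappa k}\qquad(y\in K,\ k\geq1).
\end{equation}
Indeed, the maximum over $y$ of the left-hand side is submultiplicative in $k$. For the integer $k$ of (C2), a Taylor expansion in $s$ shows that it is smaller than 1 when $s$ is small.

Given balls $B_1,\dots,B_J$, we shall integrate over pairs $\omega=(u,j)$, where $u$ is a nonempty word and $1\leq j\leq J$. The measure, again denoted by $P$, gives to each $\A^k\times\{j\}$ its product probability. We write $g_\omega=g_u$, $|\omega|=|u|$ and $B_\omega=B_j$. The ball with the same center as $B$ and $t$ times its radius is $tB$.

\begin{proposition}\label{PROPDEC}
Let $\eta>0$ and $H>0$. There exist an integer $L$ and balls $B_1,\dots,B_J$, of the same radius $\delta\leq1/2$, with the following property. For every large $n$, there are a Borel set $\Omega_n$ of pairs and numbers $\Lambda_\omega\geq1$, depending only on $|\omega|$, such that
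\begin{enumerate}[(a)]
\item $\mu\leq\int_{\Omega_n}g_\omega(\mu|_{B_\omega})\,dP(\omega)$;
\item for $\omega\in\Omega_n$, the map $g_\omega$ has ratios in $[\Lambda_\omega^{-1}2^{-n},2^{-n}]$ on $3B_\omega$, and $|g_\omega'|\leq2^{-n}$ there;
\item $\Lambda_\omega\leq2^{\eta n}$ if $|\omega|\leq Ln$, and $\int_{\Omega_n\cap\{|\omega|>Ln\}}\Lambda_\omega^d\,dP(\omega)\leq2^{-Hn}$;
\item if the system is invertible, then $g_\omega(2B_\omega)\supset B\big(g_\omega(z),\Lambda_\omega^{-1}2^{-n}\big)$ for all $\omega\in\Omega_n$ and $z\in B_\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose first $L$ with $\kappa L>s+H$, then $\veps>0$ with $2\veps L<\eta$ and $2(s+d)\veps\leq\kappa$. Choose $\delta\leq1/2$ so that (C1) holds on the balls $B(y,4\delta)$, and so that $|g_i'|(z)/|g_i'|(y)\in[2^{-\veps},2^\veps]$ for $z\in B(y,4\delta)$. Cover $K$ by balls $B_1,\dots,B_J$ of radius $\delta$. If the system is invertible, compactness gives $\delta'\in(0,\delta]$ such that, for all $i$,
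\begin{equation}\label{EQINV}
\|g_i(z)-g_i(z')\|\leq\delta'\implies\|z-z'\|\leq\delta.
\end{equation}
Otherwise, let $\delta'=\delta$. Let $C_1=\max_{i,y}\big|\log|g_i'|(y)\big|$ and put $\Lambda_\omega=2^{C_1+2\veps|\omega|}/\delta'$.

For $u=i_1\dots i_k$, $y\in K$ and $0\leq l\leq k$, set
$$y_l=g_{i_{l+1}}\circ\dots\circ g_{i_k}(y),\qquad b_l=b_l(u,y)=-\sum_{p=1}^l\big(\log|g_{i_p}'|(y_p)+\veps\big).$$
We stop when $b_l$ first reaches $n$. Namely, let
\begin{align*}
T_u&=\{y\in K;\ b_l<n\textrm{ for all }l<k,\textrm{ and }b_k\geq n\},\\
R_u&=\{y\in K;\ b_l<n\textrm{ for all }l\leq k\},\\
\Omega_n&=\{(u,j);\ T_u\cap B_j\neq\varnothing\}.
\end{align*}
The set $\Omega_n$ is Borel, since it is the projection of a $\sigma$-compact set. For $y\in T_u\cup R_u$, all the $b_l$ are at most $n+C_1$, and in particular
\begin{equation}\label{EQLOWDER}
|g_u'|(y)=2^{-b_k-\veps k}\geq2^{-n-C_1-\veps k}.
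\end{equation}

\emph{Proof of (a).} The set $g_i^{-1}(R_u)$ is the disjoint union of $T_{ui}$ and $R_{ui}$. By stationarity and induction on $k$,
$$\mu=\sum_{l=1}^k\int_{\A^l}g_u(\mu|_{T_u})\,dP(u)+\int_{\A^k}g_u(\mu|_{R_u})\,dP(u).$$
By \eqref{EQMOMENT}, \eqref{EQLOWDER} and Markov's inequality, the last term has mass at most $C2^{sn+(s\veps-2\kappa)k}$, which tends to zero with $1/k$. Since the balls $B_j$ with $(u,j)\in\Omega_n$ cover $T_u$, we get (a).

\emph{Proof of (b).} Let $\omega=(u,j)\in\Omega_n$ and $y\in T_u\cap B_j$, so that $3B_j\subset B(y,4\delta)$. For the suffix $v=i_{l+1}\dots i_k$ of $u$, we have
$$2^{\veps(k-l)}|g_v'|(y)=2^{b_l-b_k}\leq1.$$
By (C1) and a decreasing induction on $l$, the map $g_v$ has ratios in
$$\big[2^{-\veps(k-l)}|g_v'|(y),\ 2^{\veps(k-l)}|g_v'|(y)\big]$$
on $B(y,4\delta)$, and $|g_v'|$ takes its values in the same interval there. The induction can continue because $g_v$ is then 1-Lipschitz on $B(y,4\delta)$, and so maps this ball into $B(y_l,4\delta)$. For $l=0$, the interval is contained in $[2^{-n-C_1-2\veps k},2^{-n}]$.

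\emph{Proof of (c).} The first assertion follows from $2\veps L<\eta$. We have just seen that $|g_u'|\geq2^{-n-C_1-2\veps k}$ at the center of $B_j$ when $(u,j)\in\Omega_n$ and $|u|=k$. By \eqref{EQMOMENT}, these pairs have measure at most $C2^{sn+(2s\veps-2\kappa)k}$. So the integral in (c) is at most
$$C\sum_{k>Ln}2^{sn+(2(s+d)\veps-2\kappa)k}\leq C2^{(s-\kappa L)n},$$
which is smaller than $2^{-Hn}$ for large $n$.

\emph{Proof of (d).} Keep $y\in T_u\cap B_j$, let $z\in B_j$ and let $\|x-g_u(z)\|\leq\rho:=\Lambda_\omega^{-1}2^{-n}$. Let $x_l$ and $z_l$ be the preimages of $x$ and $g_u(z)$ under $g_{i_1\dots i_l}$. By the proof of (b), $z_l\in B(y_l,2\delta)$. We claim that
$$\|x_l-z_l\|\leq\rho\,2^{b_l+2\veps l}\qquad(0\leq l\leq k).$$
Observe that the right-hand side never exceeds $\delta'$. The claim is true for $l=0$. If it is true for some $l<k$, then \eqref{EQINV} shows that $x_{l+1}$ and $z_{l+1}$ both lie in $B(y_{l+1},3\delta)$, and (C1) gives it for $l+1$. For $l=k$, we obtain $\|g_u^{-1}(x)-z\|\leq\delta$.
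\end{proof}

We call $\omega\in\Omega_n$ \emph{short} if $|\omega|\leq Ln$, and \emph{long} otherwise. Stationarity gives
\begin{equation}\label{EQSHORT}
\int_{\omega\ \mathrm{short}}g_\omega\mu\,dP(\omega)\leq JLn\,\mu.
\end{equation}
Let $\Omega_n(x,r)$ be the set of short $\omega\in\Omega_n$ such that $g_\omega(B_\omega)$ meets $B(x,r)$.

\begin{corollary}\label{CORWEIGHT}
For $n$ large, $x\in K$ and $r>0$,
$$\mu\big(B(x,r)\big)-2^{-Hn}\leq P\big(\Omega_n(x,r)\big)\leq Cn\,\mu\big(B(x,r+2^{-n})\big).$$
\end{corollary}
\begin{proof}
The first inequality follows from (a) and (c). If $\omega\in\Omega_n(x,r)$, then $g_\omega(B_\omega)\subset B(x,r+2^{-n})$ by (b). So $g_\omega\mu$ gives mass at least $\min_j\mu(B_j)>0$ to this ball, and we conclude by \eqref{EQSHORT}.
\end{proof}

\subsection{Connecting two balls}
\begin{lemma}\label{LEMCONNECT}
Let $B$ be a ball. There exist $\rho,c\in(0,1)$ such that, for every ball $U$ of radius at most $\rho$, one can find $k\geq1$ and a Borel set $V\subset\A^k$ with $P(V)\geq c$ and the following property: for all $v\in V$, $g_v$ maps $U$ into $B$ and has ratios in $[c,1/c]$ on $U$.
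\end{lemma}
\begin{proof}
Let $x\in K$. By (C3), the orbit of $x$ is dense, so that $g_u(x)$ is interior to $B$ (relative to $K$) for some word $u$. By continuity and (C1), there are open neighbourhoods $O_x$ of $x$ and $V_x$ of $u$ in $\A^{|u|}$ such that the maps $g_v$, $v\in V_x$, send $O_x$ into $B$ and are uniformly bi-Lipschitz on $O_x$. Moreover $P(V_x)>0$. Extract a finite cover from $(O_x)$, and take $2\rho$ smaller than a Lebesgue number of this cover.
\end{proof}

\section{The multifractal formalism, $q\in(0,1)$}\label{SECSMALL}

This section proves the second line of Theorem \ref{THMMAIN}.

\subsection{Attainable pairs}
We say that $(a,f)\in[0,+\infty)^2$ is \emph{attainable} if, for every $\eta>0$, there are arbitrarily large integers $n$ and $n$-separated sets $Z$ such that
$$\card(Z)\geq2^{n(f-\eta)}\quad\textrm{and}\quad m_n(x)\geq2^{-n(a+\eta)}\textrm{ for all }x\in Z.$$
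The attainable pairs form a closed set, and they satisfy
\begin{equation}\label{EQATT}
f\leq qa-\tau(q)\quad\textrm{for all }q>0.
\end{equation}

\begin{lemma}\label{LEMATT}
For $q>0$ and $a\in\{\tau'(q^+),\tau'(q^-)\}$, the pair $\big(a,qa-\tau(q)\big)$ is attainable. If $\tau'(0^+)$ is finite, then $\big(\tau'(0^+),-\tau(0^+)\big)$ is attainable.
\end{lemma}
\begin{proof}
Fix $q>0$. Consider integers $n$ along which $S_n(q)=2^{-n\tau(q)+o(n)}$, and $n$-separated sets realizing at least half of $S_n(q)$. The points with $m_n(x)<2^{-Hn}$ contribute at most $C2^{(d-qH)n}$, which is negligible for a large fixed $H$. Hence there is an integer $l\in[0,Hn]$ such that the number $M$ of points with $2^{-l-1}<m_n(x)\leq2^{-l}$ satisfies $M2^{-ql}\geq S_n(q)/(Cn)$. Any limit point $(a_q,f_q)$ of $(l/n,(\log M)/n)$ is attainable, and it gives equality in \eqref{EQATT} at $q$. Since \eqref{EQATT} holds at all the other positive parameters, $a_q\in[\tau'(q^+),\tau'(q^-)]$. It remains to take the limit of $(a_{q'},f_{q'})$ as $q'\downarrow q$, $q'\uparrow q$ or $q'\downarrow0$.
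\end{proof}

\begin{lemma}\label{LEMBLOCK}
Let $(a,f)$ be attainable and let $\eta\in(0,1]$. There is a finite family $\mathcal B$ of balls of radius at most $1/2$ with the following property. For every $\rho>0$, there are arbitrarily large integers $n$ for which one can find $B\in\mathcal B$, a ball $U$ of radius $\rho$, an integer $k$ and Borel sets $W_1,\dots,W_M\subset\A^k$ such that
\begin{enumerate}[(i)]
\item $M\geq2^{n(f-\eta)}$, and $P(W_l)\geq2^{-n(a+\eta)}$ for each $l$;
\item for $w\in\bigcup_lW_l$, $g_w$ maps $B$ into $U$ and has ratios in $[2^{-(1+\eta)n},2^{-n}]$ on $B$;
\item $\dist\big(g_w(B),g_{w'}(B)\big)\geq2^{-n}$ if $w\in W_l$, $w'\in W_{l'}$ and $l\neq l'$.
\end{enumerate}
\end{lemma}
We call these data a \emph{block of order $n$}, and the sets $W_l$ its \emph{classes}. By (iii), the classes are disjoint. Nothing is required about the overlaps inside a class.

\begin{proof}
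Apply Proposition \ref{PROPDEC} with $\eta$ and $H=a+2$, and let $\mathcal B=\{B_1,\dots,B_J\}$. Take a large $n$ and a set $Z$ as in the definition of an attainable pair, with $\eta/2$ in place of $\eta$. For $x\in Z$, Corollary \ref{CORWEIGHT} gives $P\big(\Omega_n(x,2^{-n})\big)\geq m_n(x)/2$. So there are $k\leq Ln$ and $j\leq J$ such that
$$W_x=\big\{w\in\A^k;\ (w,j)\in\Omega_n(x,2^{-n})\big\}$$
has measure at least $m_n(x)/(2JLn)$. For $w\in W_x$ we have $g_w(B_j)\subset B(x,2^{1-n})$.

Keeping a proportion at least $1/(Cn)$ of the points of $Z$, we may assume that $k$ and $j$ do not depend on $x$, that $Z$ is $(n-3)$-separated, and that $Z$ lies in a ball of radius $\rho/2$. Let $U$ be the double of this ball and let $B=B_j$. For large $n$, the sets $W_x$ satisfy (i), (ii) and (iii).
\end{proof}

\subsection{A random concatenation of blocks}
\begin{proposition}\label{PROPNU}
Let $(a,f)$ be a convex combination of two attainable pairs. There is a probability measure $\nu$ on $K$ such that, uniformly in $x\in K$,
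\begin{equation}\label{EQNU}
\nu\big(B(x,2^{-n})\big)\leq2^{-nf+o(n)}\min\big(1,\,2^{na}m_{n-1}(x)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta$ and $1-\theta$ be the weights of the two pairs. For $p\geq1$, let $\mathcal B_p$ be the union of the two families given by Lemma \ref{LEMBLOCK} for $\eta=1/p$. Choose $\rho(p)$ and $c(p)$ so that Lemma \ref{LEMCONNECT} holds with these constants for every $B\in\mathcal B_1\cup\dots\cup\mathcal B_p$, and so that $\mu(B)\geq c(p)$ for these balls. For each of the two pairs, fix a block with parameters $\eta=1/p$ and $\rho=\rho(p)$, whose order is at least $p\log(1/c(p))$. These are the two blocks \emph{of stage $p$}.

We now form a sequence of blocks, indexed by $t\geq1$. The $t$-th block has stage $p_t$, where $(p_t)$ is nondecreasing and tends to infinity so slowly that the orders of both blocks of stage $p_t$ are $o(t)$. Its data are denoted by $n_t,B_t,U_t,M_t$, and its pair by $(a_t,f_t)$. We put $c_t=c(p_t)$ and $N_t=n_1+\dots+n_t$. We use the first pair at step $t$ if the previous blocks attached to this pair have total order less than $\theta N_{t-1}$, and the second pair otherwise. Since $n_{t+1}=o(N_t)$, the share of the first pair in $N_t$ tends to $\theta$. Thus
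\begin{equation}\label{EQAVER}
\begin{gathered}
\sum_{l\leq t}n_la_l=aN_t+o(N_t),\qquad\sum_{l\leq t}n_lf_l=fN_t+o(N_t),\\
\sum_{l\leq t}\log\frac1{c_l}\leq\sum_{l\leq t}\frac{n_l}{p_l}=o(N_t).
\end{gathered}
\end{equation}
Fix $B_0\in\mathcal B_1$, and let $V_t$ be the set of words given by Lemma \ref{LEMCONNECT} for $U=U_t$ and $B=B_{t-1}$.

Choose independent random words $v_t$ and $w_t$, $t\geq1$, as follows. The law of $v_t$ is $P$ conditioned on $V_t$. To get $w_t$, choose uniformly one of the $M_t$ classes of the $t$-th block, and then use $P$ conditioned on this class. Put
$$h_t=g_{v_t}\circ g_{w_t}:B_t\to B_{t-1},\qquad G_t=h_1\circ\dots\circ h_t.$$
On $B_t$, the map $h_t$ has ratios in $[\lambda_t,\lambda_t']$, where $\lambda_t=c_t2^{-(1+1/p_t)n_t}$ and $\lambda'_t=c_t^{-1}2^{-n_t}$. By \eqref{EQAVER}, both $\lambda_1\cdots\lambda_t$ and $\lambda_1'\cdots\lambda_t'$ are of the form $2^{-N_t+o(N_t)}$. The compact sets $G_t(B_t)$ therefore decrease to a random point $\xi$. We define $\nu$ as the law of $\xi$.

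\emph{First bound.} Condition on all the $v_t$. We claim that a compact set $F$ of diameter less than $\lambda_1\cdots\lambda_t$ meets $G_t(B_t)$ with probability at most $(M_1\cdots M_t)^{-1}$. Indeed, two sets $h_1(B_1)$ coming from different classes are at distance at least $c_12^{-n_1}\geq\lambda_1$. So $F$ can be met for at most one class, and this class is chosen with probability $1/M_1$. If $t>1$, then for each value of $w_1$ the set $B_1\cap h_1^{-1}(F)$ has diameter less than $\lambda_2\cdots\lambda_t$, and it has to meet $h_2\circ\dots\circ h_t(B_t)$. The claim follows by induction on the number of factors.

Given a large $n$, take the largest $t$ with $\lambda_1\cdots\lambda_t>2^{1-n}$. Then $N_t=n+o(n)$, and
$$\nu\big(B(x,2^{-n})\big)\leq(M_1\cdots M_t)^{-1}\leq2^{-nf+o(n)}.$$

\emph{Second bound.} Take now the smallest $t$ with $\lambda'_1\cdots\lambda'_t\leq2^{-n}$. Again $N_t=n+o(n)$. The word $u=v_1w_1\dots v_tw_t$ has a deterministic length $k$. The classes of a block being disjoint, the law of $u$ has a density with respect to $P$ which is at most
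$$D=\prod_{l\leq t}c_l^{-1}2^{n_l(a_l-f_l+2/p_l)}=2^{n(a-f)+o(n)}.$$
If $\xi\in B(x,2^{-n})$, then $g_u(B_t)\subset B(x,2^{1-n})$, so that $g_u\mu$ gives mass at least $\mu(B_t)\geq c_t$ to the latter ball. Taking expectations and using stationarity, we get
$$c_t\,\nu\big(B(x,2^{-n})\big)\leq D\int_{\A^k}g_u\mu\big(B(x,2^{1-n})\big)\,dP(u)=D\,m_{n-1}(x).$$
Since $c_t=2^{-o(n)}$, this completes the proof of \eqref{EQNU}.
\end{proof}

\subsection{Existence of the limit}
Let $q\in(0,1)$. By Lemma \ref{LEMATT}, there is an attainable pair with $qa-f=\tau(q)$. Let $\nu$ be the associated measure. Since $\min(1,y)\leq y^q$ for $y\geq0$, \eqref{EQNU} yields
$$\nu\big(B(x,2^{-n})\big)\leq2^{n\tau(q)+o(n)}m_{n-1}(x)^q.$$
Summing over a maximal $n$-separated set, we find $1\leq2^{n\tau(q)+o(n)}S_{n-1}(q)$ along all the integers. Hence $\tau(q)$ is a limit.

\subsection{The lower estimate}
Let $\alpha\in[\tau'(1^-),\tau'(0^+)]$ be finite. Set
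$$f=\inf_{0<q<1}\big(q\alpha-\tau(q)\big)\geq\tau^*(\alpha),\qquad\Delta(q)=q\alpha-\tau(q)-f.$$
We claim that $(\alpha,f)$ is a convex combination of two attainable pairs, and that
\begin{equation}\label{EQDELTA}
\inf_{0<q<1}\frac{\Delta(q)}{q(1-q)}=0.
\end{equation}
By concavity, at least one of the following cases occurs.
\begin{itemize}
\item $\alpha\in[\tau'(q^+),\tau'(q^-)]$ for some $q\in(0,1)$. Then $\Delta(q)=0$, and $(\alpha,f)$ lies between the two pairs attached to $q$ by Lemma \ref{LEMATT}.
\item $\alpha=\tau'(1^-)$. Then $f=\alpha-\tau(1)$, the pair $(\alpha,f)$ is attainable, and $\Delta(q)=o(1-q)$ as $q\uparrow1$.
\item $\alpha=\tau'(0^+)$. Then $f=-\tau(0^+)$, the pair $(\alpha,f)$ is attainable, and $\Delta(q)=o(q)$ as $q\downarrow0$.
\end{itemize}
This proves the claim.

Let $\nu$ be given by Proposition \ref{PROPNU} for $(\alpha,f)$. Fix $\gamma>0$, write $y_n(x)=2^{n\alpha}m_{n-1}(x)$, and let $F_n=\{x\in K;\ |\log y_n(x)|\geq\gamma n\}$. For $q\in(0,1)$ and $x\in F_n$, looking separately at the cases $y_n(x)\geq2^{\gamma n}$ and $y_n(x)\leq2^{-\gamma n}$, we see that
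$$\min\big(1,y_n(x)\big)\leq2^{-q(1-q)\gamma n}\,y_n(x)^q.$$
We sum \eqref{EQNU} over a maximal $n$-separated subset of $F_n$, and we get
$$\nu(F_n)\leq2^{n(q\alpha-f-q(1-q)\gamma)+o(n)}S_{n-1}(q)\leq2^{n(\Delta(q)-q(1-q)\gamma)+o(n)}.$$
By \eqref{EQDELTA}, this is summable for a suitable $q$. Since $\gamma$ is arbitrary, the Borel--Cantelli lemma gives $\nu\big(E(\alpha)\big)=1$. On the other hand, $\nu\big(B(x,2^{-n})\big)\leq2^{-nf+o(n)}$ for all $x$. By the mass distribution principle, $\dimh\big(E(\alpha)\big)\geq f\geq\tau^*(\alpha)$. Together with Lemma \ref{LEMUPPER}, this shows that the formalism holds at $\alpha$.

\section{The multifractal formalism, $q>1$ and $q<0$}\label{SECCONVEX}

We now prove the first and the third lines of Theorem \ref{THMMAIN}. Throughout this section, either $q>1$, or $q<0$ and the system is invertible. Observe that each $S_N(q)$ is finite, because $\inf_Km_N>0$.

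\subsection{A local estimate}
Let $S_N(q;x,n)$ be defined as $S_N(q)$, the supremum being restricted to the $N$-separated subsets of $B(x,2^{1-n})$.

\begin{lemma}\label{LEMLOCAL}
Let $\eta\in(0,1/2)$ and $H>0$. For $n$ large enough, the following holds for all $N\geq n$ and all $x\in K$.
\begin{enumerate}[(a)]
\item If $q>1$, then $S_N(q;x,n)\leq2^{\eta n}\big(m_{n-2}(x)^q+2^{-Hn}\big)S_{N-n}(q)$.
\item If $q<0$ and $m_n(x)\geq2^{-Hn}$, then $S_N(q;x,n)\leq2^{\eta n}m_n(x)^qS_{N-n'}(q)$, where $n'=\lfloor(1-\eta)n\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset B(x,2^{1-n})$ be $N$-separated.

(a) Apply Proposition \ref{PROPDEC} with the parameters $\eta'=\eta/(2dq)$ and $H$. For $z\in Z$, put $F_{\omega,z}=B_\omega\cap g_\omega^{-1}\big(B(z,2^{-N})\big)$, so that
$$m_N(z)\leq\int_{\Omega_n}\mu(F_{\omega,z})\,dP(\omega).$$
A short $\omega$ contributes only if it belongs to $\Omega_n(x,3\cdot2^{-n})$, and this set has measure at most $Cn\,m_{n-2}(x)$ by Corollary \ref{CORWEIGHT}. For a fixed $\omega$, the sets $F_{\omega,z}$ have diameter at most $2\Lambda_\omega2^{n-N}$, and each point lies in at most $C$ of them. Minkowski's inequality, Lemma \ref{LEMOVERLAP} and Proposition \ref{PROPDEC}(c) give
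$$\Big(\sum_{z\in Z}m_N(z)^q\Big)^{1/q}\leq C\big(n2^{d\eta'n}m_{n-2}(x)+2^{-Hn}\big)S_{N-n}(q)^{1/q}.$$
This implies (a) for large $n$.

(b) Apply Proposition \ref{PROPDEC} at level $n'$, with the parameters $\eta$ and $3H$. Let $\Omega=\Omega_{n'}(x,2^{-n})$. For large $n$, Corollary \ref{CORWEIGHT} gives
$$P(\Omega)\geq m_n(x)-2^{-3Hn'}\geq m_n(x)/2.$$
Let $\omega\in\Omega$. Each $z\in Z$ is at distance at most $3\cdot2^{-n}$ from $g_\omega(B_\omega)$. Moreover, for large $n$,
$$\Lambda_\omega^{-1}2^{-n'}\geq2^{-(1-\eta^2)n}\geq3\cdot2^{-n}.$$
By Proposition \ref{PROPDEC}(d), the point $z_\omega=g_\omega^{-1}(z)$ therefore belongs to $2B_\omega$. Now $g_\omega$ is $2^{-n'}$-Lipschitz on $3B_\omega$, and $2^{n'-N}\leq2^{-\eta n}\leq\delta$. It follows that $\{z_\omega;\ z\in Z\}$ is $(N-n')$-separated, and that $g_\omega$ maps $B(z_\omega,2^{n'-N})$ into $B(z,2^{-N})$. By \eqref{EQSHORT},
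$$m_N(z)\geq\frac1{JLn}\int_\Omega m_{N-n'}(z_\omega)\,dP(\omega)\geq\frac{m_n(x)}{2JLn}\int_\Omega m_{N-n'}(z_\omega)\,\frac{dP(\omega)}{P(\Omega)}.$$
The function $t\mapsto t^q$ is decreasing and convex. Jensen's inequality thus yields
\begin{align*}
\sum_{z\in Z}m_N(z)^q&\leq\Big(\frac{m_n(x)}{2JLn}\Big)^q\int_\Omega\sum_{z\in Z}m_{N-n'}(z_\omega)^q\,\frac{dP(\omega)}{P(\Omega)}\\
&\leq(2JLn)^{|q|}m_n(x)^qS_{N-n'}(q).\qedhere
\end{align*}
\end{proof}

\subsection{Existence of the limit}
Let $\ell$ and $\ell'$ be the liminf and the limsup of $\frac1n\log S_n(q)$. We have to show that $\ell'\leq\ell$.

Suppose first that $q>1$. We sum Lemma \ref{LEMLOCAL}(a), with $H=d(q+1)$, over the points $x$ of a maximal $n$-separated set. Since $S_{n-2}(q)\geq C^{-1}2^{-dqn}$, we get
$$S_N(q)\leq C2^{\eta n}S_{n-2}(q)S_{N-n}(q)\qquad(N\geq n).$$
Iterating with $n$ fixed, we find $\ell'\leq\eta+\frac1n\log\big(CS_{n-2}(q)\big)$ for every large $n$. Hence $\ell'\leq\eta+\ell$, and $\eta$ is arbitrary.

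Suppose now that $q<0$. We may assume that $\ell<+\infty$. Consider integers $n$ along which $\frac1n\log S_n(q)$ tends to $\ell$. Since $m_n(x)^q\leq S_n(q)$, there is $H$ such that $m_n\geq2^{-Hn}$ on $K$ for all these $n$. Summing Lemma \ref{LEMLOCAL}(b), we get
$$S_N(q)\leq2^{\eta n}S_n(q)S_{N-n'}(q)\qquad(N\geq n).$$
Hence $\ell'\leq\big(\eta n+\log S_n(q)\big)/n'$. This gives $\ell'\leq(\eta+\ell)/(1-\eta)$, and we let $\eta$ tend to zero.

\subsection{A one-sided Gibbs measure}
Put $e=2$ if $q>1$, and $e=0$ if $q<0$.

\begin{lemma}\label{LEMGIBBS}
Suppose that $\tau(q)$ is finite. There is a probability measure $\nu$ on $K$ such that, for all $\eta,H>0$, for $n$ large enough and for all $x\in K$,
$$\nu\big(B(x,2^{-n})\big)\leq2^{n(\tau(q)+\eta)}\big(m_{n-e}(x)^q+2^{-Hn}\big).$$
\end{lemma}
\begin{proof}
For each $k\geq1$, the sequence $\log S_N(q)+N\big(\tau(q)+1/k\big)$ tends to $+\infty$ with $N$, because $\tau(q)$ is a limit. So there is $N_k\geq k$ at which it exceeds all its previous values. This means that
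\begin{equation}\label{EQRECORD}
S_{N_k-l}(q)\leq2^{l(\tau(q)+1/k)}S_{N_k}(q)\qquad(0\leq l\leq N_k).
\end{equation}
Choose an $N_k$-separated set $Z_k$ realizing at least half of $S_{N_k}(q)$. Let $\nu_k$ be the probability measure proportional to $\sum_{z\in Z_k}m_{N_k}(z)^q\delta_z$, and let $\nu$ be a weak limit point of $(\nu_k)$. The ball $B(x,2^{-n})$ lies in the interior of $B(x,2^{1-n})$, so that
$$\nu\big(B(x,2^{-n})\big)\leq\limsup_{k\to+\infty}\frac{2S_{N_k}(q;x,n)}{S_{N_k}(q)}.$$
If $q>1$, we conclude by Lemma \ref{LEMLOCAL}(a) and \eqref{EQRECORD}. If $q<0$, the finiteness of $\tau(q)$ gives $H_0$ such that $m_n\geq2^{-H_0n}$ on $K$ for all large $n$. Then Lemma \ref{LEMLOCAL}(b) and \eqref{EQRECORD} bound the right-hand side by $2^{1+\eta n+n'\tau(q)}m_n(x)^q$. Since $n-n'\leq\eta n+1$ and $\eta$ is arbitrary, this is enough.
\end{proof}

\subsection{The lower estimate}
Assume that $\tau$ is finite near $q$ and that $\alpha=\tau'(q)$ exists. Let $\nu$ be given by Lemma \ref{LEMGIBBS}. For $\gamma>0$, let
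$$F_n^\pm=\big\{x\in K;\ \pm\big(\log m_{n-e}(x)+n\alpha\big)\geq\gamma n\big\}.$$
Choose $t>0$ so small that $\tau(q\pm t)\geq\tau(q)\pm t\alpha-t\gamma/2$. On $F_n^\pm$, we have
$$m_{n-e}(x)^q\leq2^{n(\pm t\alpha-t\gamma)}m_{n-e}(x)^{q\pm t}.$$
Summing the estimate of Lemma \ref{LEMGIBBS} over a maximal $n$-separated subset of $F_n^\pm$, we obtain
\begin{align*}
\nu(F_n^\pm)&\leq C2^{n(\tau(q)+\eta)}\Big(2^{n(\pm t\alpha-t\gamma)}S_{n-e}(q\pm t)+2^{(d-H)n}\Big)\\
&\leq2^{n(\eta-t\gamma/2)+o(n)}+C2^{n(\tau(q)+\eta+d-H)}.
\end{align*}
This is summable if $\eta$ is small and $H$ is large. Therefore $\nu\big(E(\alpha)\big)=1$. For $x\in E(\alpha)$, Lemma \ref{LEMGIBBS} with $H>|q|\alpha$ gives
$$\liminf_{r\to0}\frac{\log\nu\big(B(x,r)\big)}{\log r}\geq q\alpha-\tau(q).$$
By the mass distribution principle, $\dimh\big(E(\alpha)\big)\geq q\alpha-\tau(q)\geq\tau^*(\alpha)$. In view of Lemma \ref{LEMUPPER}, the proof of Theorem \ref{THMMAIN} is complete.

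\section{The Frisch--Parisi formula and the examples}\label{SECFP}

\subsection{Expandable points}
\begin{lemma}\label{LEMEXP}
Suppose that the system is invertible. A point which is not expandable belongs to $E(+\infty)$. If all the points are expandable, there is $H$ such that $m_n\geq2^{-Hn}$ on $K$ for all $n\geq1$.
\end{lemma}
\begin{proof}
Suppose that $x$ is not expandable. Apply Proposition \ref{PROPDEC} with $\eta=1$ and any $H$. If $\omega$ belonged to $\Omega_n(x,2^{-2n})$, then (d) would give $g_\omega^{-1}(x)\in2B_\omega$, and (b) would give $|g_\omega'|(g_\omega^{-1}x)\leq2^{-n}$. So this set is empty, and Corollary \ref{CORWEIGHT} yields $m_{2n}(x)\leq2^{-Hn}$ for large $n$. Hence $x\in E(+\infty)$.

Suppose now that all the points are expandable. By (C1), continuity and compactness, there exist $\lambda,\rho,c\in(0,1)$ with the following property. For each $x\in K$, there is a set $V$ of words of equal length, with $P(V)\geq c$, such that $g_v$ is $\lambda$-Lipschitz on $B(g_v^{-1}x,\rho)$ for all $v\in V$. Let $\phi(r)=\inf_{x\in K}\mu\big(B(x,r)\big)>0$. Stationarity gives $\phi(\lambda r)\geq c\,\phi(r)$ for $r\leq\rho$, and it suffices to iterate.
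\end{proof}

\subsection{Proof of Theorem \ref{THMFP}}
Assertion (b) follows from the existence of a point in $E(+\infty)$. In case (a), Lemma \ref{LEMEXP} shows that $E(+\infty)$ is empty and that $\tau$ is finite, hence continuous, on $\mathbb R$. Since $S_n(t)\leq S_n(0)\leq S_n(-t)$ for $t>0$, it follows that $\tau(0)$ is a limit too.

Let now $q>0$, or let $q$ be any real number in case (a). The left-hand side of \eqref{EQFP} is $\tau(q)$, and the right-hand side is at least $\tau(q)$ by Lemma \ref{LEMUPPER}. Take points of differentiability $q_k\notin\{0,1\}$ tending to $q$. The numbers $\alpha_k=\tau'(q_k)$ are bounded, and Theorem \ref{THMMAIN} gives
$$q\alpha_k-\dimh\big(E(\alpha_k)\big)=\tau(q_k)+(q-q_k)\alpha_k\longrightarrow\tau(q).$$
This proves \eqref{EQFP}.

\subsection{Proof of Corollary \ref{COREX}}
In each case, we restrict the maps to $K=\supp(\mu)$, which they send into itself. Condition (C1) follows from the uniform continuity of the derivatives. In case (a), (C2) is obvious and every orbit is dense in the attractor.

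In case (b), the stationary measure is unique and its exponent $\iint\log|g'|(y)\,d\mu(y)dP(g)$ is negative (\cite{Fur63}; see \cite{BQ16} for spheres of any dimension). Every nonempty invariant compact set carries a stationary measure, so that uniqueness implies (C3). In case (c), we use two results which can be found in \cite{Mal17}. In the absence of an invariant probability measure, the support of an ergodic stationary measure is a minimal invariant compact set, and its exponent is negative.

In both cases, all the stationary measures thus have a negative exponent, and (C2) follows by a standard argument. If it failed, there would be points $y_k\in K$ with $\int_{\A^k}\log|g_u'|(y_k)\,dP(u)\geq0$. By the chain rule, any weak limit point of $\frac1k\sum_{l=0}^{k-1}\int_{\A^l}\delta_{g_u(y_k)}\,dP(u)$ would be a stationary measure with nonnegative exponent.

Finally, $g(K)=K$ for all $g\in\supp(P)$ if $K$ is the whole space, or if each $g^{-1}$ is a product of elements of $\supp(P)$.

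\section{Concluding remarks}\label{SECCONC}

\subsection{The $L^q$-dimensions}
In \cite{Bay12}, for $q\neq1$, the dimensions $\underline D_\mu(q)$ and $\overline D_\mu(q)$ are the liminf and the limsup, as $r\to 0$, of
$$\frac{\log I_\mu(r,q)}{(q-1)\log r},\qquad\textrm{where }I_\mu(r,q)=\int_K\mu\big(B(x,r)\big)^{q-1}d\mu(x).$$
Our results carry over to these integrals.

\begin{proposition}
Let $\mu$ be a stationary measure of a conformal system. Then
$$\underline D_\mu(q)=\overline D_\mu(q)=\frac{\tau(q)}{q-1}$$
for all $q>0$, $q\neq1$. If the system is invertible and all the points are expandable, this is true for all $q\neq1$.
\end{proposition}
\begin{proof}
Put $I_n=I_\mu(2^{-n},q)$. By monotonicity in $r$, it suffices to show that $\log I_n=-n\tau(q)+o(n)$. We use repeatedly that $m_n(z)\leq m_{n-1}(x)$ when $\|x-z\|\leq2^{-n}$. For $q>1$, this gives $C^{-1}S_{n+1}(q)\leq I_n\leq CS_{n-1}(q)$. For $q<1$, it gives $I_n\leq S_{n+1}(q)$, and only the lower bound remains.

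Let $Z$ be $n$-separated. If $q\in(0,1)$, then $CI_n\geq\sum_{x\in Z}m_n(x)m_{n-1}(x)^{q-1}$. H\"older's inequality yields $S_n(q)\leq CI_n^qS_{n-1}(q)^{1-q}$, which is enough.

If $q\leq0$, fix $\eta>0$ and let $N=n+\lceil\eta n\rceil$. By Lemma \ref{LEMEXP}, $m_N\geq2^{-HN}$. So, for each $x\in Z$, there is $j\in(n,N]$ with $m_j(x)\geq c\,m_{j-1}(x)$, where $c=2^{-H(1+1/\eta)}$. Then
$$\int_{B(x,2^{-j})}m_N(z)^{q-1}d\mu(z)\geq c\,m_{j-1}(x)^q\geq c\,m_n(x)^q.$$
Summing over $x$, we get $CI_N\geq S_n(q)$, and we let $\eta$ tend to zero.
\end{proof}

\subsection{Phase transitions}
Theorem \ref{THMMAIN} says nothing about the exponents which are attached only to a corner of $\tau$ outside $(0,1)$, or only to $q=\pm\infty$. For $q>1$, some restriction at the corners is unavoidable, even for Furstenberg measures.

\begin{example}\label{EXCORNER}
Let $q_0>1$, $\beta=1-1/q_0$ and $p=2^{-\beta}$. Let $g$ be a M\"obius map of the circle with an attracting fixed point $x_0$ of multiplier $1/2$. Let $P$ choose $g$ with probability $p$, and a uniformly distributed rotation otherwise. If $\sigma$ is the normalized Lebesgue measure, the stationary measure is $\mu=(1-p)\sum_{k\geq0}p^kg^k\sigma$. The density of $g^k\sigma$ is a Poisson kernel, comparable to $2^{-k}/(4^{-k}+\|x-x_0\|^2)$. Hence the density of $\mu$ is comparable to $\|x-x_0\|^{\beta-1}$, and
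$$\tau(q)=\min(q-1,\beta q).$$
This function has a corner at $q_0$. For every $\alpha\in(\beta,1)=(\tau'(q_0^+),\tau'(q_0^-))$, the set $E(\alpha)$ is empty, although $\tau^*(\alpha)=(\alpha-\beta)/(1-\beta)$ is positive.
\end{example}

We do not have such an example on the negative axis.

\begin{question}
Let $\mu$ be the stationary measure of a finitely supported symmetric law on $PSL_2(\mathbb R)$ without invariant probability measure. Can $\tau$ have a corner at some $q<0$? If so, does the formalism hold on the corresponding interval?
\end{question}

\end{document}
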